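\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,parskip,hyperref}
\numberwithin{equation}{section}
\makeatletter\@addtoreset{paragraph}{section}\makeatother
\renewcommand{\theparagraph}{\S\arabic{section}.\arabic{paragraph}}
\newcommand{\pg}{\paragraph{\hspace{-0.4cm}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Gb}{\bar{\Gamma}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
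\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dlog}{dlog}

\title{Threefold flops and quivers with potential\\ via Weinstein 6-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Ginzburg algebra of any Jacobi-finite quiver with potential, over any field of characteristic zero, is Morita equivalent to the wrapped Fukaya category of a Weinstein 6-manifold with a B-field. For rational potentials, the B-field is only a choice of signs. In particular, the derived contraction algebra of every smooth 3-fold flop, whether of type $A$, $D$ or $E$, has a Weinstein mirror. We also obtain the noncommutative crepant resolutions of all these flops, and of all quotients of $\C^3$ by finite subgroups of $SL_3(\C)$, as completed wrapped Floer cohomology algebras. The manifolds are built by Dehn surgery, starting from a class in algebraic $K_3$.
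\end{abstract}

\section{Introduction}

\pg Take the lens space $L(p,1)$ and a field $k$ of characteristic $p$. In degree zero, the wrapped Floer cohomology of a fibre of its cotangent bundle is the group algebra $k[\Z/p]=k[x]/(x^p)$. This is also the contraction algebra of a 3-fold flop, namely Reid's Pagoda of width $p$. Over $\C$ the coincidence evaporates, because the group algebra is semisimple. To get the flop back, we might look at local systems of high rank on a more complicated 3-manifold, and then cut out of the cotangent bundle whatever we did not want. We will see that these two moves, suitably interpreted, produce every flop and much else besides.

\pg Let $R$ be a complete local isolated compound Du Val (cDV) singularity and let $Y\to\Spec R$ be a crepant resolution. Van den Bergh \cite{VdB} attaches to $Y$ a noncommutative crepant resolution (NCCR) $\Lambda$, which we take to be basic. Killing the summand which corresponds to $\OO_Y$ gives the derived contraction algebra \cite{DW,HK,Booth}. For $cA_n$ singularities, Evans and Lekili \cite{EL} found both algebras in relative Fukaya categories of surfaces, with the equation of the singularity stored in the coefficient ring. They point out that, by a conjecture of Lekili and Segal \cite{LS}, such models should be related to absolute Fukaya categories in higher dimensions.

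The first absolute models for contraction algebras beyond the simplest cases are due to Smith and Wemyss \cite{SW}. They treat certain two-curve flops, in a characteristic dictated by the geometry, and ask which other flops can be realised. Following Asplund and Li \cite{AL}, Xie and Li \cite{XL} realised the flops $uv=\prod_i(y^{k_i}\pm x^{l_i})$ with smooth branches by plumbings of lens spaces. For types $D$ and $E$ there are results on surfaces and their deformations, most recently by Lekili \cite{Lek} and by Hong, Lau and Tan \cite{HLT}.

\pg The natural setting for the question is that of quivers with potential. Let $k$ be a field of characteristic zero and let $Q$ be a finite quiver, with loops and 2-cycles allowed. Write $S=\bigoplus_{i=1}^rke_i$ for the span of the vertices and $\Gamma_0$ for the completed path algebra. A potential $W\in\Gamma_0$ is a possibly infinite linear combination of cycles of length at least two. The {\em Ginzburg algebra} $\Gamma=\Gamma(Q,W)$ is the completed graded path algebra on:
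\begin{itemize}
\item the arrows $x$ of $Q$, in degree $0$;
\item reversed arrows $x^*$ in degree $-1$, with $dx^*=\partial_xW$;
\item loops $t_i$ in degree $-2$, with $d\sum_it_i=\sum_x[x,x^*]$.
\end{itemize}
We call $(Q,W)$ {\em Jacobi-finite} if $H^0(\Gamma)$ is finite-dimensional. Fukaya-categorical models are known for special families: zero potentials (see \cite{JKL}), potentials from triangulated surfaces \cite{Smith} or weaves (see \cite{Casals}), and some which come from Milnor fibres \cite{Li}.

Given a graded Weinstein manifold $X$ of finite type and a B-field $b\in H^2(X;k^\times)$, write $\WW(X,b)$ for the split-closed $\Z$-graded wrapped Fukaya category in which discs are weighted by $b$. There are no stops, and the coefficient ring is just $k$. A B-field with values in $\{\pm1\}$ is the usual background class for orientations.

\paragraph{Main Theorem.}\label{thm:main} We will prove the following.
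\begin{enumerate}[A.]
\item {\it Let $(Q,W)$ be a Jacobi-finite quiver with potential over $k$. There is a Weinstein 6-manifold $X$, a B-field $b$, and a Lagrangian plane $L$ split-generating $\WW(X,b)$, such that $CW^*(L,L)\simeq\Mat_N(\Gamma(Q,W))$ for some $N$. Hence
\[\WW(X,b)\simeq\perf\Gamma(Q,W).\]
If $W$ has rational coefficients, we can take $b\in H^2(X;\{\pm1\})$.} (See Section \ref{sct:finite}.)
\item {\it Let $k=\C$. Let $\Lambda$ be either the NCCR attached to a crepant resolution of a complete local isolated cDV singularity, or the basic algebra of $\C[\![x,y,z]\!]\rtimes G$ for a finite subgroup $G\subset SL_3(\C)$. There is a Weinstein 6-manifold $X$, a B-field $b$, and a Lagrangian plane $L$ split-generating $\WW(X,b)$, such that the completion of $HW^0(L,L)$ at an ideal of finite codimension is $\Mat_N(\Lambda)$. The bounded derived category of finite length $\Lambda$-modules embeds fully faithfully in $\WW(X,b)$.} (See Section \ref{sct:nccr}.)
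\end{enumerate}

\paragraph{Mirror symmetry interpretation.} The NCCR of $Y\to\Spec R$ is quasi-isomorphic to a Ginzburg algebra \cite{VdBCY}. Deleting one vertex gives the derived contraction algebra, and the resulting potential is Jacobi-finite \cite{DW,HK}. So Theorem \ref{thm:main}(A) gives an equivalence of split-closed categories
\[\WW(X,b)\simeq D^b(\operatorname{coh}Y)/\langle\OO_Y\rangle\]
for {\em every} smooth 3-fold flop. This is the statement which Xie and Li prove for their family. Theorem \ref{thm:main}(B) embeds the category of complexes supported on the exceptional curves into a wrapped Fukaya category, and recovers $D^b(\operatorname{coh}Y)$ after completion.

\paragraph{Example.} The Pagoda flops have one loop and potential $x^{n+1}$. Laufer's $cD_4$ flop has two loops and potential $x^2y-y^4$, and the potentials $x^3+xy^3+y^n$, $n\geq4$, give flops of type $E_6$ \cite{BW}. All these are rational, so they are realised over $\Q$ with no B-field beyond signs. Away from flops, Theorem \ref{thm:main}(A) presents the generalised cluster category \cite{Amiot} of any Jacobi-finite potential as the quotient of a wrapped Fukaya category by its proper objects.

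\paragraph{Remarks.} (i) The B-field cannot be dropped in general. There are only countably many Weinstein manifolds of finite type up to deformation. On the other hand, the singularities $uv=xy(x-y)(x-\lambda y)$ have a continuous modulus, which the derived contraction algebra remembers \cite{HK}.

(ii) The manifolds $X$ are large, and depend on choices. We do not claim that the simple modules are represented by embedded spheres. Part (B) is a statement about a completion: the category $\WW(X,b)$ may have other objects.

(iii) All the Floer theory we need is quoted from Ganatra, Pardon and Shende, in \ref{pg:gps}. Their gluing theorem is written for B-fields with values in $\{\pm1\}$, which suffices for rational potentials. Otherwise we use it with $k^\times$-valued weights. This does not affect its proof, since $b$ only multiplies the count of each disc by a unit.

\paragraph{Strategy.} We imitate surgery theory \cite{Wall,CS}, with a Calabi--Yau algebra in the role of the Poincar\'e complex. A lift of its fundamental class to $K_3$ gives a 3-manifold with a ``map of nonzero degree'' to the algebra (Section \ref{sct:k}). Dehn surgery makes this map an equivalence near the simple modules (Section \ref{sct:surgery}). In the Jacobi-finite case, everything else can be removed by inverting one matrix over the group ring, and we do this geometrically (Section \ref{sct:weinstein}). The last step is modelled on the way Lazarev and Sylvan \cite{LaSy} invert primes by carving out Lagrangian discs. That 3-manifold groups can have very general local behaviour is the message of Kapovich and Millson \cite{KM}.

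\paragraph{Conventions.} We write $\Mod A$ for the derived category of left modules over a DG-algebra $A$, and call $A$ {\em connective} if $H^{>0}(A)=0$. We write $\Loc(Z)$ for the category of locally constant complexes of sheaves on $Z$, of any rank. Reversing the symplectic form and inverting $b$ replaces $\WW(X,b)$ by its opposite, so we suppress opposites. The group generated by elementary $N\times N$ matrices over a ring $J$ is $E_N(J)$.

\section{Decorated 3-manifolds}

Local systems on closed 3-manifolds have vanishing Euler form, and an isolated one is defined over a number field. To reach arbitrary quivers and arbitrary coefficients we need a slightly larger class of spaces.

\paragraph{Definition.}\label{dfn:decorated} A {\em decorated manifold} is a closed connected oriented 3-manifold $M$ containing finitely many disjoint handlebodies $H$. Each $H$ is equipped with an ordered list of characters
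\[\chi_1,\ldots,\chi_m\colon\pi_1(\partial H)\to k^\times\]
whose restrictions to the {\em meridian subgroup} $\ker(\pi_1\partial H\to\pi_1H)$ are pairwise distinct. Write $M^\circ$ for the complement of the interiors of the handlebodies, and $\pi=\pi_1(M^\circ)$.

Let $\CC(M)$ be the homotopy fibre product of categories whose objects consist of $E\in\Loc(M^\circ)$ together with, for each $H$:
\begin{itemize}
\item a diagram $0=F_0\to F_1\to\cdots\to F_m=E|_{\partial H}$ in $\Loc(\partial H)$;
\item objects $G_p\in\Loc(H)$ and isomorphisms $\gr_p:=\operatorname{Cone}(F_{p-1}\to F_p)\cong\chi_p\otimes G_p|_{\partial H}$.
\end{itemize}
The {\em stalk} of an object is the stalk of $E$ at the basepoint. Given a matrix $\sigma\in\Mat_n(\Z[\pi])$, let $\CC(M)_\sigma$ be the full subcategory of objects for which $\sigma$ acts invertibly on the sum of $n$ copies of the cohomology of the stalk.

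\paragraph{Lemma.}\label{lma:heart} {\it There are connective DG-algebras $\cA$ and $\cA_\sigma$ with $\CC(M)\simeq\Mod\cA$ and $\CC(M)_\sigma\simeq\Mod\cA_\sigma$, such that the stalk becomes the forgetful functor. The algebra $\cH:=H^0(\cA)$ is a quotient of $k[\pi]$.}

\begin{proof}
The meridian subgroup acts on $H^*(\gr_p)$ by $\chi_p$, and $H^*(F_{p-1})$ has a filtration on whose pieces it acts by the $\chi_q$ with $q<p$. So the connecting maps $H^*(\gr_p)\to H^{*+1}(F_{p-1})$ vanish. Consequently an object with zero stalk is zero, and truncating $E$, $F_p$ and $G_p$ in degrees $\leq0$ gives another object.

The stalk functor preserves limits and colimits. It is therefore corepresented by a compact generator, which gives $\cA$. The truncation $\tau_{\leq0}\cA\to\cA$ is a map of modules whose image in cohomology contains $1$, so $\cA$ is connective. The same applies to $\CC(M)_\sigma$, which is closed under limits, colimits and truncation.

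An $\cH$-module is an object with stalk in degree zero. This is a $k[\pi]$-module which admits, for each $H$, a $\pi_1(\partial H)$-invariant filtration with the meridian subgroup acting by $\chi_p$ on the $p$th piece. Such filtrations are unique and are preserved by all $k[\pi]$-linear maps, and their existence passes to submodules. So the image of $k[\pi]\to\cH$ is an $\cH$-submodule containing $1$.
\end{proof}

\pg\label{pg:sheaf} Let $E,E'$ be finite-dimensional $\cH$-modules and put $V=\Hom_k(E,E')$. Define a constructible sheaf $\VV=\VV(E,E')$ on $M$ as follows. On the interior of $M^\circ$ it is $V$. On $\partial H$ it is the subsystem $F^0V$ of filtration-preserving maps. On the interior of $H$ it is $\gr^0V=\bigoplus_p\Hom(G_p,G'_p)$. The gluing maps are the obvious ones, $V\leftarrow F^0V\to\gr^0V$. By the definition of a fibre product,
\[\RHom_{\CC(M)}(E,E')=R\Gamma(M;\VV).\]
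More generally, $\RHom(E,-)$ is a finite limit of cohomologies of compact manifolds, so $E$ is a compact object. The trace defines a map of sheaves $\VV(E,E)\to k_M$.

\paragraph{Lemma.}\label{lma:duality} {\it Composition and trace give perfect pairings
\[\Ext^{3-n}(E',E)\otimes\Ext^n(E,E')\to H^3(M;k)=k.\]
If $H$ has genus $g_H$, and $n_p,n'_p$ are the ranks of $G_p,G'_p$, then}
\begin{equation}\label{eq:euler}
\chi(E,E')=\sum_H(g_H-1)\sum_{q<p}(n_qn'_p-n_pn'_q).
\end{equation}

\begin{proof}
We check that $\VV(E,E')$ and $\VV(E',E)$ are Verdier dual, up to shift. This is clear away from $\partial H$. Put $V'=\Hom(E',E)$. On an interval transverse to $\partial H$, the compactly supported cohomology of $\VV(E',E)$ is $(V'\oplus\gr^0V')/F^0V'$, in degree one. Its pairing with $F^0V$ is $f\otimes(v,g)\mapsto\tr(fv)-\tr(\gr(f)g)$. No nonzero $f$ pairs trivially with everything, and $\dim F^0V+\dim F^0V'=\dim V+\dim\gr^0V$, so the pairing is perfect.

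Summing compactly supported Euler characteristics over the strata gives
\[\chi(E,E')=\sum_H(1-g_H)(2\dim F^0V-\dim V-\dim\gr^0V),\]
which is \eqref{eq:euler}.
\end{proof}

\section{A-side}\label{sct:weinstein}

\paragraph{Proposition.}\label{prop:weinstein} {\it For any decorated manifold $M$ and any square matrix $\sigma$ over $\Z[\pi]$, there is a Weinstein 6-manifold $X$, a B-field $b$, and a Lagrangian plane $L$ split-generating $\WW(X,b)$, with $CW^*(L,L)\simeq\cA_\sigma$. If the characters of $M$ take values in $\{\pm1\}$ then so does $b$.}

The proof concludes in \ref{pg:assembly}.

\paragraph{Blocks.}\label{pg:gps} A {\em block} is a compact oriented 3-manifold $U$, possibly with boundary, together with a closed Legendrian surface $\f$ in the cosphere bundle of its interior. We may take these to be real analytic. Let $X_U$ be the Weinstein manifold obtained from the disc cotangent bundle by rounding corners and completing. Let $\Sh_\f(U)_0$ be the category of sheaves which vanish near $\partial U$ and whose microsupport at infinity lies in $\f$. We use three facts.
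\begin{enumerate}[(a)]
\item The category of modules over the partially wrapped category $\WW(X_U,\f)$ is $\Sh_\f(U)_0$, and cotangent fibres corepresent stalks. This is \cite[Theorem 1.1]{GPS3}, followed by removal of the stop $\partial U$ \cite[Theorem 1.20]{GPS2}, whose linking discs are the fibres near $\partial U$.
\item Restriction of modules along $\WW(T^*\f)\to\WW(X_U,\f)$ is microlocalisation along $\f$ \cite[Theorem 1.4, Proposition 7.24]{GPS3}.
\item Given two blocks and an identification of their Legendrians, we can glue $X_{U_1}$ to $X_{U_2}$ along the hypersurfaces $T^*\f$ to get a Weinstein manifold $X$ \cite{Eli}. Its wrapped category is the homotopy pushout of $\WW(X_{U_1},\f)\leftarrow\WW(T^*\f)\to\WW(X_{U_2},\f)$ \cite[Theorem 1.28]{GPS2}.
\end{enumerate}
In our blocks, each component of $\f$ will carry a sheaf $\mathcal F_0$, defined over $\Z$, which is simple along it. Then $\mu hom(\mathcal F_0,-)$ identifies microsheaves on $\f$ with $\Loc(\f)$, and we get a functor $\mu\colon\Sh_\f(U)_0\to\Loc(\f)$.

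Two such identifications differ by a shift and a sign local system on each component. This is exactly the freedom we have in gluing the gradings and orientation data of the two halves, and we glue so that there is no discrepancy. We may then twist by the image of any $\chi\in H^1(\f;k^\times)$ under the Mayer--Vietoris map to $H^2(X;k^\times)$. This class is trivialised on each half, and the trivialisations differ by $\chi$. The upshot is a B-field $b$ with
\begin{equation}\label{eq:glue}
\Mod\WW(X,b)\simeq\Sh_\f(U_1)_0\times_{\Loc(\f)}\Sh_\f(U_2)_0,
\end{equation}
where the two functors to $\Loc(\f)$ are $\mu$ and $\chi\otimes\mu$.

\paragraph{Lemma (Drawing a matrix).}\label{lma:draw} {\it There is a disjoint union of handlebodies $Z$ in the interior of $M^\circ$, and a decomposition $\partial Z=R_-\cup R_+$ along circles, such that $\sigma$ acts invertibly on $E\in\Loc(M^\circ)$ if and only if $H^*(Z,R_-;E)=0$.}

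\begin{proof}
Write each entry $\sigma_{uv}$ as a sum of terms $\pm g$ with $g\in\pi$. Take oriented circles $\alpha_1,\ldots,\alpha_n,\beta_1,\ldots,\beta_n$. Plumb annular neighbourhoods of them to get an oriented surface $D$ in which $\beta_u$ crosses $\alpha_v$ once, with the given sign, for each term of $\sigma_{uv}$. Let $Z$ be $D\times[0,1]$ with 2-handles attached along the curves $\alpha_v\times0$ and $\beta_u\times1$, and let $R_-$ be the lower boundary. In other words, we read $(D,\alpha,\beta)$ as a sutured Heegaard diagram \cite{Juhasz}.

Now $Z$ is a regular neighbourhood of $2n$ discs which touch at boundary points. It is therefore a regular neighbourhood of the bipartite graph with a vertex for each disc and an edge for each crossing. Embed this graph in $M^\circ$ with its vertices near the basepoint, so that the edge for a term $\pm g$ represents $g$. Since $Z$ and $M$ are oriented, this thickens to an embedding of $Z$.

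Relative to $R_-$, the manifold $Z$ has a 1-handle for each $\alpha_v$ and a 2-handle for each $\beta_u$. The corresponding complex for $H^*(Z,R_-;E)$ is a shift of the cone of $\sigma$.
\end{proof}

\paragraph{Lemma (Inverting a matrix).}\label{lma:invert} {\it There is a block $(U,\f)$ with $\f\cong\partial Z$ such that
\[\Sh_\f(U)_0\simeq\{E\in\Loc(Z):H^*(Z,R_-;E)=0\},\]
and $\mu$ is restriction to $\partial Z$.}

\begin{proof}
Embed $Z$ in $\R^3$ so that $R_-$ and $R_+$ meet along cuspidal edges, with $Z$ locally modelled on $\{x\geq0,\ |z|\leq x^{3/2}\}$. For $E\in\Loc(Z)$, let $\mathcal F_E$ be the extension by zero of $E|_{Z\setminus R_-}$ to $\R^3$. The rank one constant local system gives a sheaf $\mathcal F_0$ which is simple along a smooth Legendrian $\f_0$ with front $\partial Z$ \cite[Example 5.3.4]{KS}.

Any compactly supported sheaf with microsupport in $\f_0$ vanishes on the connected set $\R^3\setminus Z$. By the local description of sheaves along smooth and cuspidal fronts, it also vanishes on $R_-$ and is locally constant on $Z\setminus R_-$. So $E\mapsto\mathcal F_E$ is an equivalence from $\Loc(Z)$ onto the category of such sheaves. Moreover
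\[\mu hom(\mathcal F_0,\mathcal F_E)|_{\f_0}=E|_{\partial Z},\qquad H^*(\R^3;\mathcal F_E)=H^*(Z,R_-;E).\]

Choose $t$ so that $Z$ lies in the open ball of radius $t$ about the origin. Convolution with the constant sheaf on the closed ball of radius $t$ is an autoequivalence of sheaves on $\R^3$, which quantises the geodesic flow for time $t$ \cite[Section 3]{GKS}. Both it and its inverse preserve compactness of supports, and it commutes with $\mu hom$ \cite[Theorem 7.2.1]{KS}. Let $\f$ be the image of $\f_0$ under the flow. Its front lies in the interior of a shell $U=\{\epsilon\leq|x|\leq3t\}$.

The stalk at the origin of the convolution of $\mathcal F_E$ is $R\Gamma(\R^3;\mathcal F_E)$. So this convolution belongs to $\Sh_\f(U)_0$ precisely when $H^*(Z,R_-;E)=0$.
\end{proof}

\paragraph{Proof of Proposition \ref{prop:weinstein}.}\label{pg:assembly} Let $U_1$ be the complement in $M$ of slightly shrunken open copies of $Z$ and of the handlebodies $H$. Take the surface $\partial Z$, and $m$ parallel copies of each $\partial H$ in its collar. Let $\f$ consist of their conormals, on the side for which the maps between stalks point out of the handlebodies. An object of $\Sh_\f(U_1)_0$ is a local system $E$ on $M^\circ\setminus\operatorname{int}Z$ with a diagram $0\to F_1\to\cdots\to F_m=E|_{\partial H}$ for each $H$. Its microlocalisations are $E|_{\partial Z}$ and the cones $\gr_p$.

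Let $U_2$ be the disjoint union of the block from Lemma \ref{lma:invert} and $m$ slightly enlarged copies of each $H$, each carrying the conormal of $\partial H$. Each copy of $H$ contributes $\Loc(H)$, with $\mu$ being restriction to the boundary.

Take $\chi$ to be $\chi_p$ on the $p$th copy of $\partial H$, and trivial on $\partial Z$. The right-hand side of \eqref{eq:glue} is then $\CC(M)_\sigma$, by Lemma \ref{lma:draw}. Let $L$ be the cotangent fibre at the basepoint, which we may assume lies outside $Z$. It corepresents the stalk, so Lemma \ref{lma:heart} finishes the proof.\qed

\section{Surgery}\label{sct:surgery}

\paragraph{Setup.}\label{pg:setup} Let $A$ be a connective DG-algebra with maps $S\to A\to S$ which compose to the identity, and let $S_1,\ldots,S_r$ be the corresponding one-dimensional modules. We assume:
\begin{itemize}
\item $J:=H^0(A)$ is a finitely presented $k$-algebra;
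\item $\Ext^3_A(S_i,S_i)$ is one-dimensional, and for all $n$ the composition
\[\Ext_A^{3-n}(S_j,S_i)\otimes\Ext_A^n(S_i,S_j)\to\Ext^3_A(S_i,S_i)\]
is a perfect pairing of finite-dimensional spaces.
\end{itemize}
The second condition holds for every Ginzburg algebra \cite{KY}.

A {\em marking} of rank $N$ on a decorated manifold is an object $\EE$ as in \ref{dfn:decorated}, but made of local systems of right $A$-modules, whose stalk is $A^N$ and whose $G_p$ have as stalks summands of free modules of finite rank. It defines a functor
\[\Phi=\EE\otimes_A-\colon\Mod A\to\CC(M),\]
and we put $E_i=\Phi(S_i)$. The marking is {\em elementary} if its monodromy $\pi\to GL_N(J)$ lands in $E_N(J)$. Its $i$th {\em degree} is the composite
\[\Ext^3_A(S_i,S_i)\xrightarrow{\Phi}\Ext^3(E_i,E_i)\xrightarrow{\tr}H^3(M;k)=k.\]

Suppose we attach 4-dimensional 1- or 2-handles to $M\times[0,1]$, away from the handlebodies, and extend $\EE$ over them. The classes in $H^3(M;k)$ which define the degrees then extend over the cobordism. So degrees add under connected sum. They are also unchanged by integral Dehn surgery along loops with trivial monodromy, since $\EE$ extends over the corresponding 2-handles.

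\paragraph{Theorem.}\label{thm:surgery} {\it Suppose that some decorated manifold has an elementary marking of even rank $N\geq6$ whose degrees are all nonzero. Then there is a decorated manifold with a marking of rank $N$ such that:
\begin{enumerate}[(i)]
\item $\Phi\colon\Ext^*_A(S_i,S_j)\to\Ext^*(E_i,E_j)$ is an isomorphism for all $i,j$;
\item the monodromy $k[\pi]\to\Mat_N(J)$ is surjective;
\item if the field $k$ is finitely generated, every element of $\cH$ has a nonzero scalar multiple in the image of $\Z[\pi]$, and one scalar serves for any finite set of elements.
\end{enumerate}
If $k=\Q$ and the original manifold has no handlebodies, then all the characters of the new one take values in $\{\pm1\}$.}

The proof concludes in \ref{pg:dehn}.

\paragraph{Connected sums.}\label{pg:sums} Write the monodromies of a finite set of generators of $\pi$ as products of elementary matrices. As $J$ is finitely presented, we have $J=J'\otimes_{k_0}k$, where $k_0\subset k$ is a finitely generated field and $J'$ is a finitely generated $k_0$-algebra containing the $e_i$ and the entries of these matrices. If $k$ is finitely generated, take $k_0=k$.

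Choose finitely many $\lambda\in k_0\setminus\Q$ such that the elements $\lambda+\lambda^{-1}$ generate a ring $\mathfrak o$ with fraction field $k_0$. This is possible because $2(2\lambda+(2\lambda)^{-1})-(\lambda+\lambda^{-1})=3\lambda$; if $k_0=\Q$ we need none. Choose a finitely generated subring $J_0\subset J'$ which spans $J'$ over $k_0$ and contains the $e_i$, the matrix entries, and the $\lambda^{\pm1}$.

Let $\Pi\subset GL_N(J_0)$ be generated by $E_N(J_0)$ and the diagonal matrices with entries $\sum\pm e_i$. It is finitely generated and contains $E_N(J_0)$ with finite index.

We will use the following summands. Take a standard handlebody $H\subset S^3$, distinct characters $\chi_p$ of the free group $\pi_1(S^3\setminus H)$, and a decomposition $S^N=\bigoplus P_p$ into sums of coordinate summands $e_iS$. Then $\bigoplus\chi_p\otimes P_p\otimes_SA$ is a marking. Its degrees vanish because its functor factors through $\Mod S$. Form the connected sum of $M$ with the following.
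\begin{enumerate}[(a)]
\item For each $\lambda$, a summand of genus one with $P_1=P_2=S^{N/2}$, whose characters send the meridian $\mu$ to $\lambda$ and $\lambda^{-1}$. Then
\begin{equation}\label{eq:hecke}
\mu+\mu^{-1}=\lambda+\lambda^{-1}\quad\text{in }\cH,
\end{equation}
so the image of $\Z[\pi]$ contains $\mathfrak o$. This gives (iii).
\item Pairs of summands of genus two, with sign characters. Let $\varepsilon_i$ be the basis of $\Z^r$ and put $\nu=(N,\ldots,N)-\varepsilon_i-\varepsilon_j$. In the first summand the $P_p$ have multiplicity vectors $(\varepsilon_i,\varepsilon_j,\nu)$, and in the second $(\nu,\varepsilon_i+\varepsilon_j)$. By \eqref{eq:euler}, the pair adds $\varepsilon_i\wedge\varepsilon_j$ to the Euler form. Both Euler forms are antisymmetric, so we can arrange that $\chi(E_i,E_j)=\chi_A(S_i,S_j)$ for all $i,j$.
\item Copies of $S^1\times S^2$ whose monodromies generate $\Pi$. Their markings extend over $S^1\times D^3$, so have degree zero.
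\end{enumerate}
The monodromy is now a surjection $\pi\to\Pi$; call its kernel $\pi'$. Since $\Pi$ spans $\Mat_N(J)$, we have (ii). Hence $\Phi$ is fully faithful on $J$-modules, so it is bijective on $\Ext^0$ and injective on $\Ext^1$.

Write $V_{ij}=\Hom_k(E_i,E_j)$, and let $T_{ij}\subset\Ext^1(E_i,E_j)$ be the image of $\Ext^1_A(S_i,S_j)$. By Lemma \ref{lma:heart}, $\Ext^1(E_i,E_j)$ is a subspace of $H^1(\pi;V_{ij})$. Restricting cocycles to $\pi'$ gives a map
\begin{equation}\label{eq:restrict}
\Ext^1(E_i,E_j)\to\Hom_\pi(\pi',V_{ij}).
\end{equation}
The next lemma is a simple case of the rigidity of elementary groups; compare \cite{Rap}.

\paragraph{Lemma.}\label{lma:rigid} {\it The kernel of \eqref{eq:restrict} is $T_{ij}$.}

\begin{proof}
Clearly $T_{ij}$ lies in the kernel. Let $\mathbb T$ be the algebra of upper triangular $2\times2$ matrices over $k$. An extension $c$ in the kernel gives a homomorphism $\rho\colon\Pi\to GL_N(\mathbb T)$, which is the given one modulo the radical of $\mathbb T$. The signed permutation matrices of determinant one form a finite subgroup of $E_N(J_0)$. After changing the cocycle by a coboundary, we may therefore assume that $\rho$ fixes them.

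Put $g=\rho(e_{pq}(a))$. It commutes with the diagonal sign matrices of determinant one whose $p$th and $q$th entries agree. As $N\geq5$, it consists of a $2\times2$ block in positions $\{p,q\}$ and diagonal entries $g_{uu}\in1+\operatorname{rad}\mathbb T$ elsewhere. A sign matrix whose $p$th and $q$th entries differ conjugates $g$ to $g^{-1}$. So $g_{uu}^2=1$, and hence $g_{uu}=1$. Thus $B=g-1$ is supported in rows and columns $\{p,q\}$.

For $s\neq p,q$, the matrix $B$ commutes with $B'=\rho(e_{ps}(1))-1$. Comparing entries in position $(u,s)$ gives $B_{up}B'_{ps}=0$. Since $B'_{ps}$ is a unit, column $p$ of $B$ vanishes. Using $e_{sq}(1)$ instead, row $q$ vanishes. So $\rho(e_{pq}(a))=e_{pq}(\varphi(a))$ for some $\varphi(a)\in\mathbb T$.

Conjugating by signed permutations shows that $\varphi$ is independent of $p,q$. The Steinberg relations show that $\varphi\colon J_0\to\mathbb T$ is additive and multiplicative, and $\varphi(1)$ is an invertible idempotent, so is $1$. On $E_N(J_0)$, the map $\rho$ is given by applying $\varphi$ to each entry.

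By \eqref{eq:hecke}, $\varphi$ is $\mathfrak o$-linear. It therefore extends to $J'=J_0\otimes_{\mathfrak o}k_0$, and then to a $k$-algebra map $J\to\mathbb T$. This is an extension of $J$-modules whose image under $\Phi$ agrees with $c$ on $E_N(J_0)$. Restriction to a subgroup of finite index is injective on $H^1(\Pi;V_{ij})$, so $c\in T_{ij}$.
\end{proof}

Let $D_{ij}\cong\Ext^1(E_i,E_j)/T_{ij}$ be the image of \eqref{eq:restrict}. This is what we need to kill. By duality, each Euler form is the difference of the dimensions of the two $\Ext^1$ groups. Since the Euler forms agree, $\dim D_{ij}=\dim D_{ji}$.

\paragraph{Lemma.}\label{lma:link} {\it There are $\gamma_1,\ldots,\gamma_d\in\pi'$ such that, for all $i,j$, the following pairing is perfect:}
\[D_{ij}\otimes D_{ji}\to k,\qquad c\otimes c'\mapsto\sum_a\tr\big(c(\gamma_a)c'(\gamma_a)\big).\]

\begin{proof}
The determinants of these pairings are polynomials in the images of the $\gamma_a$ in a finite-dimensional quotient of $P=(\pi')^{ab}\otimes\bar k$. The image of $\pi'$ is a subgroup which spans this quotient, so it is Zariski dense. It therefore suffices to show that each determinant separately is nonzero for some $\gamma_a\in P$. We may pad such a list with zeros, and we work over $\bar k$.

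Suppose that $V$ runs over non-isomorphic simple finite-dimensional $\pi$-modules, and that $D_V\subset\Hom_\pi(P,V)$ are finite-dimensional subspaces. Then
\begin{equation}\label{eq:onto}
P\to\bigoplus_V\Hom(D_V,V)
\end{equation}
is onto. Indeed, its image is a submodule, so has the form $\bigoplus V\otimes U_V$ with $U_V\subset D_V^*$, and no nonzero element of $D_V$ annihilates $U_V$.

Suppose $i\neq j$. As $\Pi\supset SL_N(\Z)^r$, the modules $V_{ij}$ and $V_{ji}$ are simple and non-isomorphic. Pick bases $c_a$ of $D_{ij}$ and $c'_a$ of $D_{ji}$, and vectors $v,v'$ with $\tr(vv')=1$. By \eqref{eq:onto} we can find $\gamma_a$ with $c_{a'}(\gamma_a)=\delta_{aa'}v$ and $c'_{a'}(\gamma_a)=\delta_{aa'}v'$. The matrix of the pairing is then the identity.

Suppose $i=j$, so that $V_{ii}=\mathfrak{sl}_N\oplus\bar k$. Choose a basis $\phi_a$ of $D_{ii}^*$ in which each $\phi_a$ factors through the projection of $D_{ii}$ to either $\Hom_\pi(P,\mathfrak{sl}_N)$ or $\Hom_\pi(P,\bar k)$. Choose $v_a$ in the corresponding summand with $\tr(v_a^2)=1$. By \eqref{eq:onto} there are $\gamma_a$ with $c(\gamma_a)=\phi_a(c)v_a$ for all $c$. The pairing is then $\sum\phi_a^2$.
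\end{proof}

\paragraph{Dehn surgery.}\label{pg:dehn} Represent the $\gamma_a$ by a framed link in the interior of $M^\circ$, with exterior $M_1\subset M$. Let $\VV_{ij}=\VV(E_i,E_j)$ be the sheaf from \ref{pg:sheaf}; it is constant near the link. Evaluation on longitudes and on meridians gives maps
\[\ell,\mu\colon H^1(M_1;\VV_{ij})/T_{ij}\to V_{ij}^d.\]
The kernel of $\mu$ is $H^1(M;\VV_{ij})/T_{ij}=D_{ij}$. By Lemma \ref{lma:link}, $\ell$ maps this kernel isomorphically onto a subspace $I_{ij}$, and
\[V_{ij}^d=I_{ij}\oplus I_{ji}^\perp\]
with respect to the trace pairing.

For $c\in H^1(M_1;\VV_{ij})$ and $c'\in H^1(M;\VV_{ji})$, the class $\tr(c\cup c')\in H^2(M_1;k)$ vanishes on $[\partial M_1]$. Since $\mu(c')=0$, this says that $\mu(c)$ is orthogonal to $\ell(c')$. So $\mu$ lands in $I_{ji}^\perp$.

Write $\ell=(\ell_1,\ell_2)$ in the above decomposition. For $t\neq0$, the kernel of $\ell+t\mu$ is that of $(\ell_1,t^{-1}\ell_2+\mu)$. The map $(\ell_1,\mu)$ is injective, so $\ell+t\mu$ is injective for all but finitely many $t$. Choose an integer $t$ which works for all $i,j$, and fill in $M_1$ along the slopes $\ell+t\mu$.

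The marking extends to the new manifold with the same degrees, and (ii) and (iii) persist. The new $\Ext^1(E_i,E_j)$ is the subspace of $H^1(M_1;\VV_{ij})$ on which $\ell+t\mu$ vanishes, which is $T_{ij}$. So $\Phi$ is now bijective on $\Ext^0$ and $\Ext^1$.

Because the degrees are nonzero, $\Phi$ is injective on $\Ext^3_A(S_i,S_i)$. By the perfect pairings in \ref{pg:setup}, it is injective in all degrees. By Lemma \ref{lma:duality}, the dimensions agree in all degrees. This proves Theorem \ref{thm:surgery}.\qed

\paragraph{Corollary.}\label{cor:completion} {\it For the marking produced by Theorem \ref{thm:surgery}, let $\n=\ker(\cH\to\Mat_N(S))$ and $\mathfrak r=\ker(J\to S)$. Then $\cH/\n^l\cong\Mat_N(J/\mathfrak r^l)$ for all $l$.}

\begin{proof}
A left ideal of finite codimension in a finitely generated algebra is finitely generated \cite{Lewin}. By induction, $\cH/\n^l$ is finite-dimensional, so it is an iterated extension of the $E_i$. By (i), it is $\Phi(V)$ for a $J$-module $V$. Hence the kernel of the surjection $\cH\to\Mat_N(J)$ is contained in $\n^l$.
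\end{proof}

\section{Markings from $K$-theory}\label{sct:k}

\pg\label{pg:kprime} The algebraic $K$-theory spectrum of a $k$-linear DG-category $\mathcal D$ is a module over $K(k)$. Multiplication by the elements of $k^\times=K_1(k)$ defines
\[K'(\mathcal D)=\operatorname{cofibre}\Big(\bigoplus_{\lambda\in k^\times}\Sigma K(\mathcal D)\to K(\mathcal D)\Big).\]
This is functorial in $\mathcal D$, and there is an exact sequence
\begin{equation}\label{eq:kprime}
\textstyle\bigoplus_\lambda K_{n-1}\to K_n\to K'_n\to\bigoplus_\lambda K_{n-2}\to K_{n-1},
\end{equation}
as there is for the relative groups. We call the elements $\lambda\cdot\kappa\in K_2$, with $\lambda\in k^\times$ and $\kappa\in K_1$, {\em constant symbols}. They are the source of the B-field. For a map $A\to B$ we write $K(A,B)$ for the fibre and $K(B)/K(A)$ for the cofibre.

The Dennis trace to Hochschild homology over $k$ is $K(k)$-linear, with $K(k)$ acting on the target through $HH(k/k)=k$. This last spectrum has no higher homotopy, so the trace extends to a natural map $K'(\mathcal D)\to HH(\mathcal D/k)$.

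A class $\alpha\in HH_3(A/k)$ and a finite-dimensional module $V$ give an element
\[\alpha_V\in HH_3(A,\End_kV)=\Ext^3_A(V,V)^*.\]
We call a Ginzburg algebra $\Gamma$ {\em admissible} if some $\xi\in K'_3(\Gamma)$ has a trace $\alpha$ with $\alpha_{S_i}\neq0$ for all $i$.

\pg Let $\Gb=S\oplus\bigoplus kt_i$ be the quotient of $\Gamma$ by all the $x$, $x^*$ and $t_i^2$. The extension $S_i[2]\to\Gb e_i\to S_i$ defines a class $\theta_i$. It is dual to the generator $t_i$ in the standard resolution of $S_i$ \cite{KY}, so it spans $\Ext^3_\Gamma(S_i,S_i)$.

The pair $(BGL(\Gb),BGL(S))$ is 2-connected, and its $\pi_3$ is the group of matrices over $S$. The Hurewicz theorem, applied to this pair and to its plus construction, gives
\begin{equation}\label{eq:hurewicz}
\pi_3\big(K(\Gb)/K(S)\big)\cong H_3\big(BGL(\Gb),BGL(S)\big)\cong S,
\end{equation}
where the last isomorphism is the matrix trace.

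\paragraph{Proposition.}\label{prop:marking} {\it If $\Gamma$ is admissible then, for all large $N$, some decorated manifold has an elementary $\Gamma$-marking of rank $N$ with all degrees nonzero. Its handlebodies are solid tori, and if $\xi$ comes from $K_3(\Gamma)$ there are none.}

\begin{proof}
The rings $\Gamma_0$ and $H^0(\Gamma)$ are semilocal with semisimple quotient $S$. So $\Gamma_0\to\Gamma$ is bijective on $K_0$ and onto on $K_1$, and $\pi_1(K(\Gamma)/K(\Gamma_0))=0$. By \eqref{eq:kprime}, the image of $\xi$ in $\pi_3(K'(\Gamma)/K'(\Gamma_0))$ lifts to a class
\[\zeta\in\pi_3\big(K(\Gamma)/K(\Gamma_0)\big).\]
Its boundary in $K_2(\Gamma_0)$ dies in $K'_2(\Gamma_0)$, so it is a finite sum of symbols $\{\lambda_a,p_a\}$ with $\lambda_a\in k^\times$ and $p_a\in\Gamma_0^\times$. If $\xi$ comes from $K_3(\Gamma)$, we take $\zeta$ to be its image and the sum to be empty.

Let $\bar\zeta\in S$ be the image of $\zeta$ in \eqref{eq:hurewicz}. Its Dennis trace is the image of $\alpha$ in $HH_3(\Gb/k)$, which pairs nontrivially with each $\theta_i$. As $\Gb$ is a product over the vertices, each coordinate of $\bar\zeta$ is nonzero.

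Let $E(\Gamma)\subset GL(\Gamma)$ be the union of the components which are elementary over $H^0(\Gamma)$. The space $BE^+$ is the universal cover of $BGL^+$, so $\zeta$ has a Hurewicz image in $H_3(BE(\Gamma),BE(\Gamma_0))$. Its boundary lies in $H_2(BE(\Gamma_0))=K_2(\Gamma_0)$. There, $\{\lambda_a,p_a\}$ is represented by a torus with the commuting monodromies \cite[\S8]{Milnor}
\begin{equation}\label{eq:torus}
\mu_a=\diag(\lambda_a,\lambda_a^{-1},1,1,\ldots),\qquad\ell_a=\diag(p_a,1,p_a^{-1},1,\ldots).
\end{equation}
Oriented bordism agrees with homology in degrees at most three. So our class is represented by a compact oriented 3-manifold $M^\circ$ whose boundary consists of exactly these tori. We may assume that it is connected and that it maps to $BE_N(\Gamma)$.

Fill in each torus with a solid torus whose meridian is $\mu_a$. Give it one character for each eigenvalue of $\mu_a$, trivial on $\ell_a$. The eigenspace decomposition then defines an elementary marking $\EE$.

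The class $\Phi(\theta_i)$ is that of the extension $E_i[2]\to\EE\otimes_\Gamma\Gb e_i\to E_i$. On the solid tori, $\EE$ is induced from $\Gamma_0$, and $\Gamma_0\to\Gb$ factors through $S$. This splits the extension there, and lifts its class to $H^3(M^\circ,\partial M^\circ;\End E_i)$. The lift is the $i$th component of the obstruction to compressing
\[(M^\circ,\partial M^\circ)\to(BGL_N(\Gb),BGL_N(S))\]
into $BGL_N(S)$. Its trace is therefore, up to sign, the $i$th coordinate of $\bar\zeta$.
\end{proof}

\section{Jacobi-finite potentials}\label{sct:finite}

\pg\label{pg:poly} Let $(Q,W)$ be Jacobi-finite and put $J=H^0(\Gamma)$. We may assume that $W=\sum c_ww$ is a finite sum of cycles. This is finite determinacy \cite{HZ}, and here is the argument over any field.

Let $\m\subset\Gamma_0$ be the arrow ideal, and choose $e\geq1$ so that $\m^e$ maps to zero in $J$. A potential $\delta\in\m^d$ with $d>2e$ is cyclically equivalent to $\sum u_x\partial_xW$ with $u_x\in\m^{d-e}$. The substitution $x\mapsto x-u_x$ takes $W+\delta$ to $W+\delta'$ with $\delta'\in\m^{d+1}$, up to cyclic equivalence. Iterating, $W+\delta$ is right-equivalent to $W$, so has an isomorphic Ginzburg algebra \cite{KY}.

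\paragraph{Proposition.}\label{prop:goodwillie} {\it The algebra $\Gamma$ is admissible. If $k=\Q$, the class $\xi$ can be taken from $K_3(\Gamma)$.}

\begin{proof}
We use Goodwillie's theorem \cite{Good}. If a map of connective $\Q$-algebras is onto on $H^0$ with nilpotent kernel, then the Chern character identifies the relative groups
\[K_n\otimes\Q\cong HC^-_n\cong HC_{n-1}.\]
Here cyclic homology is taken over $\Q$, and the Dennis trace corresponds to Connes' operator $B$. The theorem applies to $\Gamma\to\Gb\to S$. The Chern character is multiplicative, so multiplication by $\lambda\in K_1(k)$ sends $[a]\in HC_0$ to $\pm[\lambda^{-1}a\otimes\lambda]\in HC_1$ (see \cite{Loday}).

Consider $\tau=\sum t_i\in HC_2(\Gb,S)$. We compute its boundary in $HC_1(\Gamma,\Gb)$ using Connes' complex. It lifts to the chain $\sum t_i\pm\sum x^*\otimes x$, whose boundary is $\pm\sum\partial_xW\otimes x$. Modulo boundaries we have $a\otimes a'a''\equiv aa'\otimes a''+a''a\otimes a'$. Applying this repeatedly to $c_w\otimes w$ gives
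\[\sum_x\partial_xW\otimes x\equiv\sum_wc_w\otimes w=-\sum_ww\otimes c_w.\]
All the chains we used contain an arrow, so they vanish over $\Gb$. Hence $\partial\tau=\pm\sum_wc_w\cdot[c_ww]$, where $[c_ww]\in HC_0(\Gamma,\Gb)$ and $c_w$ acts as an element of $K_1(k)$.

Clearing denominators and torsion, some positive multiple $n\tau$ comes from an element of $K_3(\Gb)$ whose boundary in $K_2(\Gamma,\Gb)$ is a sum of constant symbols. Its image in $K_3'(\Gb)$ therefore lifts to $\xi\in K'_3(\Gamma)$. The trace of $\xi$ maps to $n\sum1\otimes t_i\in HH_3(\Gb/k)$, which pairs with $\theta_i$ to give $\pm n$.

If $k=\Q$ then $c_w\otimes w=1\otimes c_ww$ is a boundary, so the lift exists in $K_3(\Gamma)$.
\end{proof}

\paragraph{Lemma.}\label{lma:recognise} {\it Let $\varphi\colon A\to B$ be a map of connective DG-algebras which induces an isomorphism of finite-dimensional algebras on $H^0$. Suppose that restriction is bijective on $\Ext^*$ between simple modules. Then $\varphi$ is a quasi-isomorphism.}

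\begin{proof}
Let $V$ be simple. The cone of $B\otimes_AV\to V$ is bounded above and has no maps to shifts of simple modules. A nonzero module over a finite-dimensional algebra has a simple quotient, so this cone has no top cohomology and must vanish. Thus $\operatorname{Cone}(\varphi)\otimes_AV=0$ for every simple $V$. For the same reason, $\operatorname{Cone}(\varphi)=0$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:main}(A).} Let $k_0$ be the field generated by the coefficients of $W$. The map $\Gamma_{k_0}\otimes k\to\Gamma_k$ is an isomorphism on $H^0$ and matches the standard resolutions of the simple modules, so it is a quasi-isomorphism by Lemma \ref{lma:recognise}. We may therefore assume that $k=k_0$ is finitely generated.

By Propositions \ref{prop:goodwillie} and \ref{prop:marking}, we can apply Theorem \ref{thm:surgery} to $A=\Gamma$. Since $\mathfrak r^e=0$, Corollary \ref{cor:completion} gives
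\[\n^e=\n^{e+1},\qquad\cH/\n^e=\Mat_N(J).\]
Let $y=(y_1,\ldots,y_n)^T$ be generators of $\n^e$ as a left ideal. Then $y=uy$ for some $u\in\Mat_n(\n)$. By Theorem \ref{thm:surgery}(iii), a nonzero scalar multiple of $1-u$ is the image of a matrix $\sigma\in\Mat_n(\Z[\pi])$.

If $\sigma$ acts invertibly on an $\cH$-module then, as $(1-u)y=0$, the module is killed by $\n^e$. Conversely, $u$ is nilpotent modulo $\n^e$, so $\sigma$ acts invertibly on every $\cH/\n^e$-module. Therefore $H^0(\cA_\sigma)=\Mat_N(J)$, and $\Phi$ lands in $\CC(M)_\sigma$.

The stalk of $\Phi(V)$ is $V^N$. So, after the Morita equivalence $\Mod\Gamma\simeq\Mod\Mat_N(\Gamma)$, the functor $\Phi$ is restriction along an algebra map
\[\varphi\colon\cA_\sigma\to\Mat_N(\Gamma).\]
We have just seen that $H^0(\varphi)$ is an isomorphism. By Theorem \ref{thm:surgery}(i) and Lemma \ref{lma:recognise}, $\varphi$ is a quasi-isomorphism. Proposition \ref{prop:weinstein} now provides $X$, $b$ and $L$. If $k=\Q$ then all the characters are signs, and so is $b$.\qed

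\section{Noncommutative crepant resolutions}\label{sct:nccr}

\pg In this section $k=\C$, and $\Lambda$ is as in Theorem \ref{thm:main}(B). It is a complete 3-Calabi--Yau algebra with local centre, so it is quasi-isomorphic to the Ginzburg algebra of a connected quiver \cite{VdBCY}. Goodwillie's theorem no longer applies, and we must find the class $\xi$ by hand.

For quotient singularities this is quick. Induce the symbol $\{1+x,1+y,1+z\}$ from $\C[\![x,y,z]\!]$ to the skew group ring. For an irreducible representation $V$ of $G$, the group $\Ext^3(V,V)$ restricts onto the multiples of the identity in $\Ext^3_{\C[\![x,y,z]\!]}(V,V)=\End_\C V$. The trace of the symbol is $dx\wedge dy\wedge dz$ at the origin, so $\alpha_V$ takes the value $\pm\dim V$. Hence $\Lambda$ is admissible.

\paragraph{Proposition.}\label{prop:cdv} {\it The NCCR of a crepant resolution $Y\to\Spec R$ of a complete local isolated cDV singularity is admissible.}

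We will write a volume form on $Y$ as the trace of a class in $K'_3(Y)$. We first do this on a branched cover which has a simultaneous resolution, and then push forward. Differential forms below are continuous, that is, they are formed from the finite module of differentials of the complete local ring. The proof concludes in \ref{pg:simples}.

\paragraph{Base change.} Choose $s\in R$ such that $R/s$ is Du Val, and let $\omega_0$ generate the dualising module of $R$ over $\C[\![s]\!]$. Let $F$ be the completed path algebra of the doubled affine Dynkin quiver of the same type, with vertex algebra $S'$ and arrows $x,\bar x$. Put $\rho=\sum[x,\bar x]$, let $\delta$ be the minimal imaginary root, and let $\mathfrak h=\{a:\sum\delta_ia_i=0\}$.

Consider stable representations of dimension $\delta$ satisfying $\rho=\sum a_ie_i$, for a generic stability condition. Their moduli space is a simultaneous resolution of the pullback to $\mathfrak h$ of the semiuniversal deformation of $R/s$, and the form
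\[\omega=\sum\tr(dx\wedge d\bar x)\]
is symplectic on its fibres \cite{Kron,CaSl}. For some $m$, the ring $R'=R[z]/(z^m-s)$ is induced from this deformation by an arc $a(z)$ in $\mathfrak h$ with $a(0)=0$.

Write $R'=\C[\![x_1,x_2,x_3,z]\!]/(f)$. The ideal generated by $f$ and the $\partial f/\partial x_i$ has finite colength, because $R$ and $R/s$ have isolated singularities. By Tougeron's implicit function theorem \cite{Toug}, changing $a(z)$ at sufficiently high order does not change $R'$ as a $\C[\![z]\!]$-algebra. So we may assume that $q_i=\exp a_i(z)$ is a polynomial at every vertex except the extending one. There $\delta_0=1$ and $q_0=\prod_{i\neq0}q_i^{-\delta_i}$. Thus all the $q_i$ are units of
\[O=\C[z]_{(z)}.\]

Let $Y'\to\Spec R'$ be the induced resolution, with tautological bundle $\mathcal T$, and put $\Lambda'=\End\mathcal T$. Paths act topologically nilpotently, so we get a map $F\to\Lambda'$ sending $\exp\rho$ to $\sum q_ie_i$. Finally, $\omega=h\omega_0$ for a unit $h\in R'$.

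\paragraph{Lemma.}\label{lma:k1} {\it The element $\exp\rho$ is trivial in $K_1(F)$.}

\begin{proof}
We find elements $U_y$, one for each arrow $y$ of the doubled quiver and running in the opposite direction, with
\[\exp\rho=\prod_y(1+yU_y)(1+U_yy)^{-1}.\]
This suffices, since $1+yU$ and $1+Uy$ agree in $K_1$. Suppose the equation holds modulo paths of length $d$. By the Baker--Campbell--Hausdorff formula, the logarithm of the ratio of the two sides lies in the closed span of commutators. Its leading term is a combination of cycles of length $d$, so has the form $\sum[y,u_y]$. Replacing $U_y$ by $U_y+u_y$ makes the equation hold to the next order.
\end{proof}

\paragraph{A relative class in $K_2$.} We have a commutative square
\[\begin{matrix}S'[v^{\pm1}]&\longrightarrow&F\\ \downarrow&&\downarrow\\ S'\otimes O&\longrightarrow&\Lambda'\end{matrix}\]
in which $v$ maps to $\exp\rho$ and to $\sum q_ie_i$. By Lemma \ref{lma:k1}, there is a class $\eta\in\pi_2(K(F)/K(S'[v^{\pm1}]))$ with boundary $[v]$.

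Trivialise the summands of $\mathcal T$ at the generic point of $Y'$. Hochschild chains of $\Lambda'$ then give rational differential forms by
\[\vartheta(a_0\otimes\cdots\otimes a_n)=\tfrac1{n!}\tr(a_0\,da_1\wedge\cdots\wedge da_n),\]
and $\vartheta$ kills boundaries. We claim that $\vartheta$ sends the trace of $\eta$ to $\pm\omega$ modulo $dz$.

In each degree, $\vartheta$ takes values in a finitely generated $R'$-module. It therefore extends to the Hochschild complex of $F$ completed by path length. That complex has no homology in degree two, since path algebras have none. The trace of $\eta$ is represented by a 2-chain with boundary $\pm e^{-\rho}\otimes e^\rho$. Now $e^{-\rho}\otimes e^\rho-1\otimes\rho$ bounds a completed chain of $S'[\![\rho]\!]$, on which $\vartheta$ vanishes modulo $dz$. Also $-1\otimes\rho$ is the boundary of
\[\sum(1\otimes x\otimes\bar x-1\otimes\bar x\otimes x),\]
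which $\vartheta$ sends to $\omega$. Any two 2-chains with the same boundary differ by a boundary, so the claim follows.

\paragraph{The class in $K'_3$.} Let $u=1-cz\in O^\times$ with $c\in\C^\times$. Push $\eta$ down the square and multiply by $u$ to get
\[u\cdot\eta\in\pi_3\big(K(\Lambda')/K(S'\otimes O)\big).\]
Its boundary has components $\pm\{u,q_i\}\in K_2(O)$.

These are sums of constant symbols. To see this, factorise $q_i$ into terms $(1-c'z)^{\pm1}$. If $c'=c$ then $\{u,u\}=\{-1,u\}$. Otherwise, with $u'=1-c'z$, we have $\lambda u+\lambda'u'=1$ for some $\lambda,\lambda'\in\C^\times$, and we expand the Steinberg relation $\{\lambda u,\lambda'u'\}=0$.

So the image of $u\cdot\eta$ in the relative $K'$-group lifts to a class $\xi'\in K'_3(\Lambda')$. The Dennis trace is multiplicative, and $\vartheta$ vanishes on chains of $S'\otimes O$ of degree at least two. Hence $\vartheta$ sends the trace of $\xi'$ to
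\[\pm\dlog u\wedge\omega=\pm\frac{ch}{1-cz}\,dz\wedge\omega_0.\]

Choose a resolution $Y''$ of $\Spec R'$ which maps to both $Y'$ and $Y$. Tensoring with $\mathcal T$, pulling back to $Y''$ and pushing forward gives a $\C$-linear functor $\perf\Lambda'\to\perf Y\simeq\perf\Lambda$. Let $\xi\in K'_3(\Lambda)$ be the image of $\xi'$, and let $\alpha$ be its trace.

At the generic point, this functor is a Morita equivalence followed by restriction of scalars along a finite field extension. So the 3-form on $Y$ defined by $\alpha$ is the field trace of the form above. For $0\leq j<m$, the field trace of $z^jdz$ is $ds$ if $j=m-1$, and is zero otherwise. Writing
\[\frac{ch}{1-cz}=\sum_{j<m}h_jz^j,\qquad h_j\in R,\]
we see that our 3-form is $\pm h_{m-1}\,ds\wedge\omega_0$. The value of $h_{m-1}$ at the closed point is a polynomial in $c$ with leading term $h(0)c^m$. We choose $c$ so that it is nonzero. Since $Y$ is crepant, the 3-form then vanishes nowhere on $Y$.

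\paragraph{From points to simple modules.}\label{pg:simples} Let $V$ be the $\Lambda$-module corresponding to a closed point $y\in Y$. Then $\End V=\C$ and $\Ext^3(V,V)=\bigwedge^3T_yY$. The functional $\alpha_V$ is the value of the 3-form at $y$, so it is nonzero.

For finite length modules, the functionals $\alpha_V$ are cyclic: $\alpha_V(fg)=\alpha_{V'}(gf)$ for $g\colon V\to V'$ and $f\in\Ext^3(V',V)$. By Calabi--Yau duality, they correspond to a natural endomorphism $\beta$ of the identity functor. If $S_i$ and $S_j$ have a non-split extension then $\beta_{S_i}=\beta_{S_j}$. The quiver is connected, so these scalars are all equal. If they were zero, $\beta_V$ would be nilpotent, and hence zero for the module of a point. So $\alpha_{S_i}\neq0$ for all $i$, which proves Proposition \ref{prop:cdv}.\qed

\paragraph{Proof of Theorem \ref{thm:main}(B).} Proposition \ref{prop:marking} gives an elementary $\Lambda$-marking, of large even rank, with nonzero degrees. We cannot apply Theorem \ref{thm:surgery} directly, because $\Lambda$ is not finitely presented, so we first approximate.

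Write $R$ for the centre of $\Lambda$. It is the completion of a finitely generated algebra $R_1$ at a maximal ideal, and we can choose $R_1$ so that $\Lambda=\Lambda_1\otimes_{R_1}R$ for a module-finite $R_1$-algebra $\Lambda_1\supset S$. For quotient singularities this is clear. An isolated cDV singularity is algebraic by finite determinacy. The summands of the module defining $\Lambda$ are locally free on the punctured spectrum, so they descend to the henselisation \cite{Elkik}.

As $\Lambda$ is an ordinary ring, the marking is determined by a homomorphism $\pi\to E_N(\Lambda)$ which has the form \eqref{eq:torus} on each boundary torus, up to conjugation. Write the images of generators as products of elementary matrices. The relations in $\pi$ and the boundary conditions become finitely many polynomial equations over $R_1$. By Artin approximation \cite{Artin}, they have a solution over an \'etale neighbourhood which agrees with the given one modulo any chosen power of the maximal ideal.

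Each $\theta_i$ is represented by a Yoneda extension of finite length modules, so a sufficiently good approximation has the same degrees. Replacing $R_1$ by the \'etale neighbourhood, we obtain an elementary $\Lambda_1$-marking with nonzero degrees.

Now $\Lambda_1$ is finitely presented, and $\Ext$ groups between finite length $\Lambda$-modules are the same over $\Lambda_1$ as over $\Lambda$. Apply Theorem \ref{thm:surgery} to $A=\Lambda_1$, and then Proposition \ref{prop:weinstein} with $\sigma=1$. We get $X$, $b$ and $L$ with $HW^0(L,L)=\cH$. By Corollary \ref{cor:completion}, the $\n$-adic completion of $\cH$ is $\Mat_N(\Lambda)$. The functor $\Phi$ is fully faithful on the triangulated category generated by the $S_i$. It sends this category to compact objects by \ref{pg:sheaf}, that is, into $\WW(X,b)$.\qed

\begin{thebibliography}{99}\small
\bibitem{Amiot} C. Amiot, Cluster categories for algebras of global dimension 2 and quivers with potential, {\em Ann. Inst. Fourier} 59 (2009).
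\bibitem{Artin} M. Artin, Algebraic approximation of structures over complete local rings, {\em Publ. Math. IH\'ES} 36 (1969).
\bibitem{AL} J. Asplund and Y. Li, Persistence of unknottedness of clean Lagrangian intersections, arXiv:2501.09110.
\bibitem{Booth} M. Booth, The derived contraction algebra, preprint, 2019.
\bibitem{BW} G. Brown and M. Wemyss, The classification of smooth 3-fold flops, arXiv:2610.31073.
\bibitem{CS} S. Cappell and J. Shaneson, The codimension two placement problem and homology equivalent manifolds, {\em Ann. of Math.} 99 (1974).
\bibitem{Casals} R. Casals, Algebraic and geometric aspects of Demazure weaves, arXiv:2611.17155.
\bibitem{CaSl} H. Cassens and P. Slodowy, On Kleinian singularities and quivers, in {\em Singularities}, Progr. Math. 162 (1998).
\bibitem{DW} W. Donovan and M. Wemyss, Noncommutative deformations and flops, {\em Duke Math. J.} 165 (2016); Twists and braids for general 3-fold flops, {\em J. Eur. Math. Soc.} 21 (2019).
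\bibitem{Eli} Y. Eliashberg, Weinstein manifolds revisited, {\em Proc. Sympos. Pure Math.} 99 (2018).
\bibitem{Elkik} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, {\em Ann. Sci. \'ENS} 6 (1973).
\bibitem{EL} J. Evans and Y. Lekili, Noncommutative crepant resolutions of $cA_n$ singularities via Fukaya categories, arXiv preprint, 2023.
\bibitem{GPS2} S. Ganatra, J. Pardon and V. Shende, Sectorial descent for wrapped Fukaya categories, {\em J. Amer. Math. Soc.} 37 (2024).
\bibitem{GPS3} S. Ganatra, J. Pardon and V. Shende, Microlocal Morse theory of wrapped Fukaya categories, {\em Ann. of Math.} 199 (2024).
\bibitem{Good} T. Goodwillie, Relative algebraic $K$-theory and cyclic homology, {\em Ann. of Math.} 124 (1986).
\bibitem{GKS} S. Guillermou, M. Kashiwara and P. Schapira, Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems, {\em Duke Math. J.} 161 (2012).
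\bibitem{HLT} H. Hong, S.-C. Lau and J. Tan, Mirror functor for deformed preprojective algebras, arXiv:2608.05764.
\bibitem{HK} Z. Hua and B. Keller, Cluster categories and rational curves, {\em Geom. Topol.} 28 (2024).
\bibitem{HZ} Z. Hua and G. Zhou, Noncommutative Mather--Yau theorem and its applications to Calabi--Yau algebras, preprint, 2018.
\bibitem{JKL} W. Jeong, D. Karabas and S. Lee, Proper modules over Ginzburg dg algebras and compact Fukaya categories of plumbings, arXiv:2605.08969.
\bibitem{Juhasz} A. Juh\'asz, Holomorphic discs and sutured manifolds, {\em Algebr. Geom. Topol.} 6 (2006).
\bibitem{KM} M. Kapovich and J. Millson, On representation varieties of 3-manifold groups, arXiv:1303.2347.
\bibitem{KS} M. Kashiwara and P. Schapira, {\em Sheaves on manifolds}, Springer, 1990.
\bibitem{KY} B. Keller and D. Yang, Derived equivalences from mutations of quivers with potential, {\em Adv. Math.} 226 (2011).
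\bibitem{Kron} P. Kronheimer, The construction of ALE spaces as hyper-K\"ahler quotients, {\em J. Differential Geom.} 29 (1989).
\bibitem{LaSy} O. Lazarev and Z. Sylvan, Prime-localized Weinstein subdomains, arXiv:2009.09490.
\bibitem{Lek} Y. Lekili, Kodaira fibres and wrapped Floer cohomology, arXiv:2609.23884.
\bibitem{LS} Y. Lekili and E. Segal, Equivariant Fukaya categories at singular values, arXiv:2304.10969.
\bibitem{Lewin} J. Lewin, Free modules over free algebras and free group algebras: the Schreier technique, {\em Trans. Amer. Math. Soc.} 145 (1969).
\bibitem{Li} Y. Li, Koszul duality via suspending Lefschetz fibrations, arXiv:1710.09186.
\bibitem{Loday} J.-L. Loday, {\em Cyclic homology}, Springer, 1992.
\bibitem{Milnor} J. Milnor, {\em Introduction to algebraic $K$-theory}, Princeton, 1971.
\bibitem{Rap} I. Rapinchuk, On linear representations of Chevalley groups over commutative rings, {\em Proc. London Math. Soc.} 102 (2011).
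\bibitem{Smith} I. Smith, Quiver algebras as Fukaya categories, {\em Geom. Topol.} 19 (2015).
\bibitem{SW} I. Smith and M. Wemyss, Double bubble plumbings and two-curve flops, arXiv:2010.10114.
\bibitem{Toug} J.-C. Tougeron, {\em Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
\bibitem{VdB} M. Van den Bergh, Three-dimensional flops and noncommutative rings, {\em Duke Math. J.} 122 (2004).
\bibitem{VdBCY} M. Van den Bergh, Calabi--Yau algebras and superpotentials, {\em Selecta Math.} 21 (2015).
\bibitem{Wall} C. T. C. Wall, {\em Surgery on compact manifolds}, Academic Press, 1970.
\bibitem{XL} B. Xie and Y. Li, Plumbings of lens spaces and crepant resolutions of compound $A_n$ singularities, arXiv:2511.22837.
\end{thebibliography}

\end{document}
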